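\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}

\newcommand{\R}{\mathbb R}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Ad}{Ad}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}

\begin{document}

\title[Eigenfunction expansions in negative curvature]{Eigenfunction expansions in negative curvature: no order of summation converges in $L^p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that on a closed real-analytic manifold of negative curvature, other than an arithmetic locally symmetric space, no orthonormal basis of Laplace eigenfunctions is a Schauder basis of $L^p$, $p\neq 2$, however it is ordered or grouped. More precisely, an $L^p$ bounded orthogonal projection that commutes with the Laplacian selects a proportion of the spectrum which is a multiple of $1/N$, where $N$ is the index of the fundamental group in its commensurator. The main tool is a theorem that locates the kernel of an arbitrary $L^p$ spectral multiplier at high frequency.
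\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a closed connected Riemannian manifold of dimension $n\ge2$, let $A=\sqrt{-\Delta}$, and let $(\varphi_j)$ be an orthonormal basis of $L^2(M)$ with $A\varphi_j=\lambda_j\varphi_j$ and $\lambda_1\le\lambda_2\le\cdots$. Spectral multipliers on $M$ are the operators
$$
m(A)f=\sum_j m(\lambda_j)\langle f,\varphi_j\rangle\varphi_j .
$$
They are bounded on $L^p(M)$, $1<p<\infty$, when $m$ satisfies H\"ormander's condition; see Seeger and Sogge \cite{SS}. The sharp cutoffs $E_\lambda=\chi_{[0,\lambda]}(A)$ behave differently. By Fefferman's theorem on the ball multiplier \cite{F} and the transplantation results of Mityagin \cite{Mi} and of Kenig, Stanton and Tomas \cite{KST}, they are uniformly bounded on $L^p$ only for $p=2$.

On the flat torus, convergence for $1<p<\infty$ is restored by summing over cubes, that is, by changing the order of the terms. This raises the question of whether the eigenfunctions of other spaces admit a good order. Fefferman, Hajduk and Robinson \cite{FHR} pointed out the lack of such an order for bounded domains. Acosta Babb found one for three triangles \cite{AB1} and discussed the problem for the disc \cite{AB2}, where Balodis and C\'ordoba \cite{BC} had obtained convergence in mixed norms.

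In this paper we consider manifolds with chaotic geodesic flow, for which the two classical obstructions do not settle the question. The first, unboundedness of $\|\varphi_j\|_{L^p}\|\varphi_j\|_{L^{p'}}$, is not expected to occur in negative curvature. The second, transplantation, only detects the local proportion of selected eigenfunctions, and for a general order this proportion can be a smooth function.

Write $M=\Gamma\backslash X$, where $X$ is the universal cover, and let $G$ be the isometry group of $X$. The commensurator $\Gamma^+$ consists of all $\gamma\in G$ such that $\Gamma\cap\gamma\Gamma\gamma^{-1}$ has finite index in both $\Gamma$ and $\gamma\Gamma\gamma^{-1}$. We assume that the metric is real-analytic and that one of the following holds:
\begin{enumerate}
\item[(H1)] the geodesic flow of $M$ is ergodic and $G$ is discrete;
\item[(H2)] $M$ is locally symmetric, negatively curved, and not arithmetic.
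\end{enumerate}
Then $N=[\Gamma^+:\Gamma]$ is finite. Under (H1) we have $\Gamma^+=G$, and under (H2) finiteness is a theorem of Margulis \cite[Chapter IX]{Ma}. In negative sectional curvature the geodesic flow is ergodic \cite{An}, and $G$ is discrete unless $X$ is symmetric \cite{Eb}. So our hypotheses cover all negatively curved real-analytic manifolds except the arithmetic ones. They also cover the ergodic real-analytic metrics on $\mathbb S^2$ of \cite{BG}.

By an \emph{invariant projection} we mean an orthogonal projection on $L^2(M)$ that commutes with $\Delta$. For such a projection we set
$$
D(P,\lambda)=\frac{\Tr (PE_\lambda)}{\Tr E_\lambda}.
$$
Our main result is as follows.

\begin{thm}\label{main}
Let $M$ be real-analytic and satisfy {\rm (H1)} or {\rm (H2)}. Let $1\le p<\infty$, $p\ne2$.\\
(a) No sequence of invariant projections of finite rank converges strongly to the identity on $L^p(M)$. In particular, no orthonormal basis of eigenfunctions is a Schauder basis of $L^p(M)$, in any order and with any grouping of terms.\\
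(b) If $P$ is an invariant projection bounded on $L^p(M)$, then $\lim_{\lambda\to\infty}D(P,\lambda)$ exists and belongs to $\{0,\frac1N,\frac2N,\dots,1\}$.\\
(c) If $P_k$ are invariant projections, uniformly bounded on $L^p(M)$, and $h_k\to0^+$, then every limit point of $D(P_k,1/h_k)$ belongs to $\{0,\frac1N,\frac2N,\dots,1\}$.
\end{thm}

Fractions do occur: if $\Gamma$ is normal in $\Gamma^+$, averaging over $\Gamma^+/\Gamma$ gives the limit $1/N$. We do not settle the problem for arithmetic manifolds or for metrics that are merely smooth.

The proof rests on Theorem \ref{loc} below. Boundedness on $L^p$ forces the kernel of a multiplier to concentrate, and commutation with the wave group forces the set where it concentrates to preserve many distances. This set is then shown to lie within a bounded number of wavelengths of the graphs of elements of $\Gamma^+$. As a consequence, the high frequency limit of a projection is a projection-valued $N\times N$ symbol, whose trace is an integer. Averaging along the wave group in the Hilbert--Schmidt norm is a technique from quantum ergodicity \cite{Sh,Z,CV}. Here it is applied to operators whose position in phase space is not known in advance.

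\section{Preliminary material}

This section contains three lemmas. We denote the distance on $M$ and on $X$ by $d$, and we identify tangent and cotangent vectors. Fix $\tau>0$ such that $4\tau$ is less than the injectivity radius of $M$, and fix $\chi\in C_0^\infty(\tau,2\tau)$ with $\chi\ge0$ and $\int\chi=1$.

We use the Hadamard parametrix as presented in \cite{So}. It shows that for $g\in C_0^\infty(0,\infty)$ and every $K$ we have, as $h\to0$,
\begin{equation}\label{ker}
\begin{gathered}
h^n|g(hA)(x,y)|\le C_K\big(1+d(x,y)/h\big)^{-K},\\
h^ng(hA)(x,\exp_xhv)\to(2\pi)^{-n}\int_{\R^n} g(|\xi|)e^{-iv\cdot\xi}\,d\xi .
\end{gathered}
\end{equation}

\begin{lem}\label{wave}
Let $\psi\in C_0^\infty(0,\infty)$ and $W_t=e^{itA}\psi(hA)$. There are a Schwartz function $\rho$ and a continuous function $b$ on $M\times M$, vanishing where $d\ge3\tau$, such that
$$
\int\chi(t)W_t(x,x')\overline{W_t(y,y')}\,dt=h^{-n}\big(e_h(x,y;x',y')+O(h)\big)
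$$
uniformly on $M^4$, where
$$
e_h(x,y;x',y')=\chi(d(x,x'))\,b(x,x')\,b(y,y')\,\rho\Big(\frac{d(x,x')-d(y,y')}{h}\Big).
$$
\end{lem}

\begin{proof}
Since $\psi(-hA)=0$, we have $W_t=\pi^{-1}\int\widehat\psi(s)\cos((t+hs)A)\,ds$. Insert the Hadamard parametrix and apply stationary phase in the angular variables. For $\tau\le t\le2\tau$ and $d=d(x,x')$ this gives the standard expansion
$$
W_t(x,x')=h^{-\frac{n+1}2}\Big[b(x,x')\,\omega\Big(\frac{t-d}h\Big)+O\Big(h\Big(1+\frac{|t-d|}h\Big)^{-2}\Big)\Big].
$$
Here $\omega(s)=c_n\int e^{isr}r^{(n-1)/2}\psi(r)\,dr$, and $b$ is the leading Hadamard coefficient multiplied by $d^{-(n-1)/2}$ and by a cutoff in $d$ that is supported in $(\tau/2,3\tau)$ and equals $1$ near $[\tau,2\tau]$. The substitution $t=d+hs$ yields the assertion with $\rho(u)=\int\omega(s)\overline{\omega(s+u)}\,ds$.
\end{proof}

The next lemma is the only place where analyticity is used. On a complete simply connected real-analytic manifold, an isometry or a Killing field defined on a connected open set extends globally; see \cite[Chapter VI, \S6]{KN} and \cite{No}.

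\begin{lem}\label{rigid}
Let $M$ be real-analytic, let $h_k\to0^+$, and let $B>0$. Let $\mu_k,\mu_k'$ be positive measures on a fixed compact subset of $X\times X$, all of whose marginals have uniformly bounded densities. Call $z=(x,y)$ and $z'=(x',y')$ adjacent if
\begin{equation}\label{adj}
\tau\le d(x,x')\le2\tau,\qquad |d(x,x')-d(y,y')|\le Bh_k .
\end{equation}
Suppose that the $\mu_k\otimes\mu_k'$ measure of the set of adjacent pairs is bounded away from zero. Then there are $C,c>0$ and, along a subsequence, a convergent sequence $\gamma_k\in G$ such that
$$
\mu_k\{(x,y):d(y,\gamma_kx)\le Ch_k\}\ge c .
$$
\end{lem}

\begin{proof}
We pass to subsequences without comment. Let $q=n(n+1)/2$. Consider the tuples $(z,\theta)$, where $\theta=(z_1',\dots,z_q')$ and $z$ is adjacent to every $z_j'=(x_j',y_j')$. By H\"older's inequality, the restrictions of $\mu_k\otimes(\mu_k')^{\otimes q}$ to these tuples have mass bounded away from zero. So they have a nonzero weak limit. Its marginals in $(x,x_1',\dots,x_q')$ and in $(y,y_1',\dots,y_q')$ have bounded densities. Hence its support contains a point $(x^*,y^*,\theta^*)$ at which the following two conditions hold, since each fails only on a null set:
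\begin{enumerate}
\item[(i)] the squares of the unit vectors $\nabla_xd(x,x_j')$, $j\le q$, span the symmetric $2$-tensors;
\item[(ii)] the vectors $\nabla_yd(y,y_j')$, $j\le n$, are linearly independent.
\end{enumerate}
By (ii) and the implicit function theorem, there are small balls $U\ni x^*$ and $V\ni y^*$ such that, for $x\in\overline U$ and $\theta$ near $\theta^*$, the equations
$$
d(y,y_j')=d(x,x_j'),\qquad j\le n,
$$
have a unique solution $y=\Phi_\theta(x)$ in $V$. This solution is analytic in $(\theta,x)$. We take the neighborhoods so small that (i) holds throughout, and that any $y\in V$ solving the equations up to $O(h_k)$ is within $O(h_k)$ of $\Phi_\theta(x)$.

By Fubini's theorem, there are $\theta_k=(x_{j,k}',y_{j,k}')_{j\le q}$, converging to a point $\theta_\infty=(x_j',y_j')_{j\le q}$ in the interior of our neighborhood of $\theta^*$, with the following property: the set $S_k$ of all $z\in U\times V$ adjacent to every entry of $\theta_k$ satisfies $\mu_k(S_k)\ge c$. On $S_k$ we have
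\begin{equation}\label{graph}
d(y,\Phi_{\theta_k}(x))=O(h_k).
\end{equation}
Consequently, for $x$ in a subset of $U$ whose volume is bounded away from zero,
\begin{equation}\label{small}
d(\Phi_{\theta_k}(x),y_{j,k}')-d(x,x_{j,k}')=O(h_k),\qquad j\le q .
\end{equation}

Let $\Phi=\Phi_{\theta_\infty}$. It follows that $d(\Phi(x),y_j')=d(x,x_j')$ on a set of positive measure, and hence on $U$ by analyticity. Upon differentiation we see that the transpose of $d\Phi$ carries a unit vector to $\nabla_xd(x,x_j')$, for each $j\le q$. By (i), $d\Phi$ is invertible and orthogonal. So $\Phi$ extends to some $\gamma\in G$. The distances to $x_j'$ and to $\gamma^{-1}y_j'$ agree on $U$, and therefore $y_j'=\gamma x_j'$.

Let $\gamma_k$ minimize
$$
\delta_k^2=\sum_{j\le q}d(\gamma_kx_{j,k}',y_{j,k}')^2
$$
over a small compact neighborhood of $\gamma$ in $G$. Then $\delta_k\to0$. By uniqueness, $\gamma_k$ agrees on $U$ with the map $\Phi_\theta$ for $\theta=(x_{j,k}',\gamma_kx_{j,k}')_{j\le q}$. Thus $\gamma_k\to\gamma$ and $d(\Phi_{\theta_k}(x),\gamma_kx)=O(\delta_k)$ on $U$. In view of \eqref{graph}, it remains to exclude the possibility that $\delta_k/h_k\to\infty$.

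In that case we write
$$
\gamma_k^{-1}y_{j,k}'=\exp_{x_{j,k}'}(\delta_kv_{j,k}),\qquad
\gamma_k^{-1}\Phi_{\theta_k}(x)=\exp_x\big(\delta_kZ(x)+o(\delta_k)\big),
$$
where $v_{j,k}\to v_j$ and $\sum|v_j|^2=1$. The vector field $Z$ comes from a derivative of $\Phi_\theta$ in $\theta$, so it is analytic on $U$. Dividing \eqref{small} by $\delta_k$ and using analyticity again, we obtain
\begin{equation}\label{lin}
\nabla_xd(x,x_j')\cdot Z(x)+\nabla_{x'}d(x,x_j')\cdot v_j=0,\qquad x\in U,\ j\le q .
\end{equation}
The second term is constant along the geodesics issuing from $x_j'$. Differentiation along them gives $\langle\nabla_uZ,u\rangle=0$ for $u=\nabla_xd(x,x_j')$. By (i), $Z$ is a Killing field, and it extends to $X$. For a Killing field, \eqref{lin} also holds with $Z(x_j')$ in place of $v_j$. Letting $x$ vary in $U$, we conclude that $v_j=Z(x_j')$. On the other hand, minimality of $\gamma_k$ along the curve $\gamma_k\exp(sZ)$ gives $\sum_jv_{j,k}\cdot Z(x_{j,k}')=0$. In the limit $\sum|v_j|^2=0$, a contradiction.
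\end{proof}

The last lemma extends Fefferman's theorem to arbitrary radial sets, and the second half of its proof is his argument \cite{F}. Related regularity properties of multipliers appear in the work of Lebedev and Olevskii \cite{LO} and of de la Salle \cite{dS}.

\begin{lem}\label{radial}
Let $n\ge2$ and $1<p<2$. Let $\sigma$ be real and suppose that $\sigma(|\xi|)$ is a Fourier multiplier of $L^p(\R^n)$. If $\sigma$ takes finitely many values on an open interval $I\subset(0,\infty)$, then it is constant a.e.\ on $I$.
\end{lem}

\begin{proof}
Suppose it is not. We first find $\delta_k\to0$, and $r_k$ in a compact subset of $I$, such that $\sigma_k(s)=\sigma(r_k+\delta_ks)$ has a nonconstant weak$^*$ limit $\sigma_\infty$.

Take two Lebesgue points at which $\sigma$ has different values, and a number $c$ between these values that is not a value of $\sigma$ on $I$. Given $\delta_k\to0$, the intermediate value theorem provides $r_k$ with $\int_0^1\sigma_k=c$. Let $\zeta\in C_0^\infty(\R)$ equal $1$ on $[0,1]$, and put
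$$
w_k(t)=\int\zeta(s)(\sigma_k(s)-c)e^{its}\,ds .
$$
The norms $\|w_k\|_{L^2}$ are bounded away from zero. Restricting the multiplier to almost every line parallel to an axis, and letting the line approach the axis, we see that $\sigma(|s|)$ is a multiplier of $L^p(\R)$. So the norms $\|w_k\|_{L^p}$ are bounded. As $p<2$, there are $t_k$ with $|w_k(t_k)|\ge c_1>0$.

If $(t_k)$ has a bounded subsequence, we obtain a weak$^*$ limit that has mean $c$ on $[0,1]$ but is not identically $c$. If $|t_k|\to\infty$, we split the support of $\zeta$ into intervals of length $2\pi/|t_k|$. On one of them the mean of $\sigma_k(s)e^{it_ks}$ is bounded away from zero. Rescaling that interval to $[0,1]$ gives new $r_k,\delta_k$ with $|\int_0^1\sigma_k(s)e^{2\pi is}ds|\ge c_2>0$. In both cases there is a nonconstant limit $\sigma_\infty$.

For a unit vector $e$, let $T_e$ be the operator with symbol $\sigma_\infty(\xi\cdot e)$. This symbol is the weak$^*$ limit of $\sigma(|r_ke+\delta_k\xi|)$. By the Marcinkiewicz--Zygmund theorem, modulation and dilation, we get Meyer's inequality
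\begin{equation}\label{meyer}
\Big\|\Big(\sum_j|T_{e_j}u_j|^2\Big)^{1/2}\Big\|_{L^{p'}}\le C\Big\|\Big(\sum_j|u_j|^2\Big)^{1/2}\Big\|_{L^{p'}} .
\end{equation}
As $\sigma_\infty$ is bounded and nonconstant, its kernel is not supported at the origin. After a dilation and a reflection, we find $u\in C_0^\infty(-\frac12,\frac12)$ whose image under the one-dimensional multiplier $\sigma_\infty$ is nonzero at the point $2$.

Given $\ve>0$, there are $2^L$ planar rectangles $R_j$ of size $1\times2^{-L}$, with long directions $e_j$, such that $|\bigcup R_j|<\ve$ and the translates $R_j-2e_j$ are disjoint \cite[Chapter X, \S1]{St}. If $n>2$, we take their products with a unit cube. Let $u_j$ be supported in $R_j-2e_j$ and given there by $u$ in the long variable. Then $\sum_j\int_{R_j}|T_{e_j}u_j|^2$ is a positive constant independent of $\ve$. By H\"older's inequality and \eqref{meyer} it is at most $C\ve^{1-2/p'}$, which is impossible for small $\ve$.
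\end{proof}

\section{Localization of spectral multipliers}

We now prove the tool on which Theorem \ref{main} depends. Let $M$ be as in that theorem, let $1<p<2$, and let $T_k$ be self-adjoint operators that commute with $\Delta$ and are uniformly bounded on $L^p(M)$. By duality and interpolation they are also uniformly bounded on $L^2(M)$. Let $h=h_k\to0^+$, fix a real $\beta\in C_0^\infty(0,\infty)$, and define
$$
F_k(x,y)=h^n\,\big(T_k\beta(hA)\big)(x,y).
$$
We also regard $F_k$ as a function on $X\times X$. For a convergent sequence $\gamma=(\gamma_k)$ in $G$, possibly constant, we set
$$
f_k^\gamma(x,v)=F_k(x,\gamma_k\exp_xhv),\qquad (x,v)\in TX .
$$
Let $Q$ be a bounded fundamental domain of $\Gamma$, and let $s_1=\mathrm{id},s_2,\dots,s_N$ represent the cosets $\Gamma s$ in $\Gamma^+$.

\begin{thm}\label{loc}
(a) The sequence $(f_k^\gamma)$ is relatively compact in $L^2_{\rm loc}(TX)$. If $f$ is a limit point, then $\int|f(x,v)|^2dv\le C$ a.e., and its symbol
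$$
a(x,\xi)=\int_{T_xX}f(x,v)e^{iv\cdot\xi}\,dv
$$
is invariant under the geodesic flow of $X$.\\
(b) Suppose that $f_k^{s_j}$ converges for each $j$, and let $a_j$ be the symbol of the limit. Then
\begin{equation}\label{planch}
\limsup_{k\to\infty}\,h^n\Tr\big(T_k^2\beta(hA)^2\big)\le(2\pi)^{-n}\sum_{j=1}^N\int_Q\int|a_j(x,\xi)|^2\,d\xi\,dx .
\end{equation}
\end{thm}

\begin{proof}
Choose $\psi\in C_0^\infty(0,\infty)$ with $0\le\psi\le1$ and $\psi=1$ on the support of $\beta$. The kernel $F_k$ is Hermitian, $F_k(\cdot,y)=h^nT_k[\beta(hA)(\cdot,y)]$, and $T_k\beta(hA)=\psi(hA)T_k\beta(hA)$. Hence \eqref{ker} gives
\begin{equation}\label{size}
|F_k|\le C,\qquad \int_M|F_k(x,y)|^p\,dx+\int_M|F_k(x,y)|^p\,dy\le Ch^n .
\end{equation}
Let $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ refer to $L^2(M\times M,h^{-n}dx\,dy)$, and put
$$
d\nu_k=h^{-n}|F_k|^2dx\,dy,\qquad F_k^\ve=F_k\,\chi_{\{|F_k|>\ve\}} .
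$$
The total mass of $\nu_k$ is $h^n\Tr(T_k^2\beta(hA)^2)$. By \eqref{size} its marginals have uniformly bounded densities, and
\begin{equation}\label{conc}
\|F_k-F_k^\ve\|^2\le C\ve^{2-p},\qquad h^{-n}|F_k^\ve|\,dx\,dy\le\ve^{-1}d\nu_k .
\end{equation}
Identifying kernels with operators, define $\mathcal EF=\int\chi(t)W_tFW_t^*\,dt$. Then $\mathcal E$ is a contraction for $\|\cdot\|$, its kernel is given by Lemma \ref{wave}, and $\mathcal EF_k=F_k$ because $T_k$ commutes with $\Delta$.

\medskip
\textbf{Step I: compactness.} This step plays the role of a velocity averaging lemma \cite{GLPS}. Fix a compact set $S\subset TX$. As the $f_k^\gamma$ are uniformly bounded, it suffices to prove relative compactness in $L^1(S)$. Replacing $F_k=\mathcal EF_k$ by $\mathcal EF_k^\ve$ changes $f_k^\gamma$ by $O(\ve^{1-p/2})$ in $L^2(S)$, so we may make this replacement with $\ve$ fixed.

By Lemma \ref{wave} and \eqref{conc}, the resulting function is, up to $O(h)$, an integral of the functions
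\begin{equation}\label{family}
(x,v)\mapsto e_h(x,\gamma_k\exp_xhv\,;x',\gamma_kx'')
\end{equation}
against a measure in $(x',x'')$ of uniformly bounded variation. Here $e_h$ is lifted to $X$, and $x',x''$ range over a compact subset of $X$. The closed absolutely convex hull of a compact set is compact. So it is enough to show that the uniformly bounded family \eqref{family} is relatively compact in $L^1(S)$.

Take a sequence in this family with $h\to0$ and with $x'$ and $x''$ convergent. The argument of $\rho$ is
$$
h^{-1}\big(d(x,x')-d(\exp_xhv,x'')\big).
$$
If $d(x',x'')=O(h)$, it converges pointwise along a subsequence in the region $\tau/2<d(x,x')<3\tau$. If $d(x',x'')/h\to\infty$, then along a subsequence the quotient $(d(x,x')-d(x,x''))/d(x',x'')$ has a limit that vanishes only on a hypersurface in that region. In this case \eqref{family} tends to $0$ a.e. In both cases dominated convergence applies, and compactness follows. The bound for $\int|f|^2dv$ comes from \eqref{size}.

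\medskip
\textbf{Step II: invariance.} The function $F_k(x,\gamma_ky)$ is annihilated by $\Delta_x-\Delta_y$. Let $\zeta\in C_0^\infty(TX)$. In normal coordinates and a radially parallel frame we have $\exp_x^{-1}y=y-x+O(|x|^3+|y|^3)$. It follows that
$$
(\Delta_x-\Delta_y)\big[\zeta(x,h^{-1}\exp_x^{-1}y)\big]=-\frac2h\sum_i(\nabla_i\partial_{v_i}\zeta)(x,h^{-1}\exp_x^{-1}y)+O(1),
$$
where the $\nabla_i$ are horizontal derivatives. Integrating against $h^{1-n}F_k(x,\gamma_ky)$ and passing to the limit, we get $\iint f\sum_i\nabla_i\partial_{v_i}\zeta=0$. After Fourier transformation in $v$, this says that $\sum_i\xi_i\nabla_ia=0$ in the sense of distributions. Since $\sum_i\xi_i\nabla_i$ generates the geodesic flow, part (a) is proved.

\medskip
\textbf{Step III: finding an isometry.} Let $L_k\to\infty$, and let $\Omega_k\subset M\times M$ be the image of
$$
\{(x,y)\in X\times X:\ d(y,sx)>L_kh\ \text{ for all }s\in\Gamma^+\}.
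$$
If $L_k$ grows slowly enough, Plancherel's theorem shows that the upper limit of the $\nu_k$ measure of the complement of $\Omega_k$ is at most the right side of \eqref{planch}. So it suffices to prove that $\nu_k(\Omega_k)\to0$.

Suppose that $\nu_k(\Omega_k)\ge c>0$ along a subsequence, and put $F_k'=F_k^\ve\chi_{\Omega_k}$. We have $\langle\mathcal EF_k,F_k'\rangle=\|F_k'\|^2$. By \eqref{conc} we can therefore fix $\ve$ so small that $|\langle\mathcal EF_k^\ve,F_k'\rangle|\ge c/2$. Lemma \ref{wave} and \eqref{conc} now give
$$
\frac c2\le\ve^{-2}\int_{\Omega_k}\int_{M\times M}\big(|e_h(x,y;x',y')|+Ch\big)\,d\nu_k(x',y')\,d\nu_k(x,y).
$$
The function $\rho$ vanishes at infinity and the $\nu_k$ have bounded mass. Thus, for a large $B$, the pairs that satisfy \eqref{adj} have $\nu_k|_{\Omega_k}\otimes\nu_k$ measure bounded away from zero.

Let $\mu_k$ be the lift of $\nu_k|_{\Omega_k}$ to $Q\times Q$, and let $\mu_k'$ be the lift of $\nu_k$ to $Q'\times Q'$, where $Q'$ is the $3\tau$-neighborhood of $Q$. Lemma \ref{rigid} provides $\gamma_k\to\gamma_\infty$ in $G$ such that
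\begin{equation}\label{mass}
\mu_k\{d(y,\gamma_kx)\le Ch\}\ge c'>0 .
\end{equation}
Under (H1) we have $\gamma_k\in\Gamma^+$, and \eqref{mass} contradicts the definition of $\Omega_k$.

\medskip
\textbf{Step IV: the locally symmetric case.} Assume (H2), and let $\dist$ be a left-invariant Riemannian distance on $G$. We reach the same contradiction once we show that
\begin{equation}\label{goal}
\gamma_\infty\in\Gamma^+,\qquad \dist(\gamma_k,\gamma_\infty)=O(h).
\end{equation}
By part (a) and \eqref{mass}, we may assume that $f_k^\gamma\to f\ne0$. Let $a$ be the symbol of $f$. By a diagonal argument we may also assume that $h^{-1}\dist(\gamma_k\alpha\gamma_k^{-1},\Gamma)$ converges in $[0,\infty]$ for each $\alpha\in\Gamma$. The elements $\alpha$ for which the limit is finite form a subgroup $\Lambda$. For every $\alpha\in\Gamma$, periodicity of $F_k$ gives
\begin{equation}\label{transl}
F_k(x,\gamma_k\alpha\exp_xhv)=f_k^\gamma(\alpha x,d\alpha\,v)\to f(\alpha x,d\alpha\,v).
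\end{equation}

If $\alpha\in\Lambda$, then $\gamma_k\alpha=\alpha'\gamma_k\exp(hZ_k)$ with $\alpha'\in\Gamma$ and a bounded sequence of Killing fields $Z_k$. Along a subsequence $Z_k\to Z$, and the left side of \eqref{transl} tends weakly to $f(x,v+Z(x))$. Translation in $v$ does not change the modulus of the symbol. Hence $|a|$ is $\Lambda$-invariant.

Next let $\alpha_1,\dots,\alpha_J$ lie in distinct cosets $\Lambda\alpha_i$. If $g_k$ is a bounded sequence in $G$ with $\dist(g_k,\mathrm{id})/h\to\infty$, then $d(g_kx,x)/h\to\infty$ locally in measure. Indeed, the fixed points of a nontrivial isometry and the zeros of a nontrivial Killing field form null sets. We apply this to $\alpha'\gamma_k\alpha_i\alpha_j^{-1}\gamma_k^{-1}$, with $i\ne j$ and $\alpha'\in\Gamma$; only finitely many $\alpha'$ matter. It follows that, for fixed $R$, the balls of radius $Rh$ about the points $\gamma_k\alpha_ix$ have disjoint images in $M$ for all $x\in Q$ outside a set of measure $o(1)$. By \eqref{size} and \eqref{transl},
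$$
\sum_{i=1}^J\int_{\alpha_iQ}\int_{|v|\le R}|f(x,v)|^2\,dv\,dx\le C,
$$
with $C$ independent of $J$ and $R$.

Thus $|a|$ is a nonzero flow-invariant function in $L^2(T(\Lambda\backslash X))$. By Moore's theorem \cite{Mo}, a flow-invariant $L^2$ function on the unit tangent bundle of $\Lambda\backslash X$ is constant. Applying this on the level sets of $|\xi|$, we find that $\Lambda\backslash X$ has finite volume. So $\Lambda$ has finite index in $\Gamma$. Since $\gamma_\infty\Lambda\gamma_\infty^{-1}\subset\Gamma$, we get $\gamma_\infty\in\Gamma^+$.

Finally, write $\gamma_k=\gamma_\infty\exp Y_k$ with $Y_k\to0$. The definition of $\Lambda$ gives $Y_k-\Ad(\alpha)Y_k=O(h)$ for each $\alpha\in\Lambda$. By Bochner's theorem, the closed negatively curved manifold $\Lambda\backslash X$ has no nonzero Killing field. So finitely many of the maps $\Ad(\alpha)$, $\alpha\in\Lambda$, have no common nonzero fixed vector, and $Y_k=O(h)$. This proves \eqref{goal} and completes part (b).
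\end{proof}

The symbol $a_1$ in Theorem \ref{loc} is invariant under $\Gamma$ and under the geodesic flow. By ergodicity, $a_1(x,\xi)=\sigma(|\xi|)$ for some function $\sigma$. From \eqref{ker}, \eqref{size} and Plancherel's theorem we obtain, for $g\in C_0^\infty(0,\infty)$,
\begin{equation}\label{trace}
h^n\Tr\big(T_k\beta(hA)g(hA)\big)\to\frac{|M|}{(2\pi)^n}\int_{\R^n}\sigma(|\xi|)g(|\xi|)\,d\xi .
\end{equation}

\section{The proof of the main result}

\begin{proof}[Proof of Theorem \ref{main}]
We begin with part (c), from which the other two parts follow.

(c) By duality and interpolation we may assume that $1<p<2$. Suppose that $D(P_k,1/h_k)\to\vartheta$, and let $\ve>0$. Choose $\beta\in C_0^\infty(0,\infty)$ with $0\le\beta\le1$, positive precisely on an interval $I\subset(0,1)$, such that the mean value $\kappa$ of $\beta(|\xi|)^2$ over the unit ball is at least $1-\ve$. Apply Theorem \ref{loc} with $T_k=P_k$, and pass to a subsequence along which all the $f_k^{s_j}$ converge.

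The function $f_k^s$ depends only on the coset $\Gamma s$. Hence the limits
$$
f_{ij}(x,v)=\lim_kF_k(s_ix,s_j\exp_xhv)=\lim_kf_k^{s_js_i^{-1}}(s_ix,ds_i\,v)
$$
exist. Let $\mathbf a=(a_{ij})$ be the matrix of their symbols. Its $i$th row is a permutation of $(a_1,\dots,a_N)$, evaluated at $(s_ix,ds_i\,\xi)$. All its diagonal entries equal $\sigma(|\xi|)$.

For $u\in C_0^\infty(TX;\mathbb C^N)$ and $x\in X$, define a function on $M$ by $U_xu=\sum_ju_j^x$. Here $u_j^x$ takes the value $u_j(x,v)$ at the image of $s_j\exp_xhv$, for $v$ in a fixed large ball, and vanishes elsewhere. Then
\begin{equation}\label{form}
\begin{split}
h^{-n}\int_X\big\langle P_k\beta(hA)&U_xu,U_xw\big\rangle_{L^2(M)}\,dx\\
&\to\sum_{i,j}\iiint f_{ij}(x,v'-v)\,u_j(x,v')\,\overline{w_i(x,v)}\,dv'\,dv\,dx\\
&=(2\pi)^{-n}\iint\big\langle\mathbf a(x,\xi)\widehat u(x,\xi),\widehat w(x,\xi)\big\rangle\,d\xi\,dx .
\end{split}
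\end{equation}
To see the convergence, substitute $x_1=\exp_xhv$ and $\exp_xhv'=\exp_{x_1}hv''$. In a local frame, the map $(x,v,v')\mapsto(x_1,v,v'')$ tends to $(x,v,v'-v)$ in $C^1$ on compact sets.

Since $P_k\beta(hA)\ge0$, formula \eqref{form} shows that $\mathbf a\ge0$. The points $s_jx$ have distinct images in $M$ for almost every $x$. So, by \eqref{ker}, the matrix associated with the identity operator is $\beta(|\xi|)\,\mathrm{Id}$. Applying \eqref{form} to the complementary projections, we find that
$$
0\le\mathbf a\le\beta(|\xi|)\,\mathrm{Id},\qquad\text{and hence}\qquad \beta\mathbf a-\mathbf a^2\ge0 .
$$
Now use $P_k^2=P_k$. By \eqref{trace} with $g=\beta$ and by \eqref{planch},
$$
\int_Q\int\beta\,a_{11}\,d\xi\,dx\le\int_Q\int(\mathbf a^2)_{11}\,d\xi\,dx .
$$
So the first diagonal entry of $\beta\mathbf a-\mathbf a^2$ vanishes a.e.\ over $Q$, and by periodicity over $X$. The other diagonal entries are its translates by the $s_i$. A nonnegative matrix with zero diagonal is zero. Therefore $\mathbf a/\beta$ is a projection for $|\xi|\in I$, and its trace $N\sigma/\beta$ is one of the integers $0,\dots,N$.

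The operators $P_k\beta(hA)$ are uniformly bounded on $L^p(M)$. In \eqref{form}, take $u$ and $w$ with only the first component nonzero, each a product of a function of $x$ and a function of $v$ in a local orthonormal frame. This shows that $\sigma(|\xi|)$ is a multiplier of $L^p(\R^n)$. Given an interval $I'$ with compact closure in $I$, multiply $\sigma$ by a function in $C_0^\infty(I)$ that equals $1/\beta$ on $I'$, and apply Lemma \ref{radial}. We conclude that $\sigma=(l/N)\beta$ on $I$ for a single integer $l\in\{0,\dots,N\}$.

By \eqref{trace} and Weyl's law,
$$
\frac{\Tr(P_k\beta(hA)^2)}{\Tr E_{1/h}}\to\frac{\kappa l}N,\qquad
\frac{\Tr\beta(hA)^2}{\Tr E_{1/h}}\to\kappa .
$$
As $\beta(hA)^2\le E_{1/h}$, we obtain $0\le\vartheta-\kappa l/N\le1-\kappa$, and so $|\vartheta-l/N|\le\ve$. Since $\ve$ was arbitrary, (c) follows.

(b) By Weyl's law, the multiplicity of $\lambda$ is $o(\Tr E_\lambda)$. So the jumps of the step function $D(P,\cdot)$ tend to zero at infinity, uniformly in $P$. Its limit points thus form an interval, and by (c) this interval is a single point of $\{0,\frac1N,\dots,1\}$.

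(a) Suppose that $P_k$ are invariant projections of finite rank converging strongly to the identity on $L^p(M)$. They are uniformly bounded by the Banach--Steinhaus theorem. As $k\to\infty$ we have $D(P_k,\lambda)\to1$ uniformly for bounded $\lambda$, whereas $D(P_k,\lambda)\to0$ as $\lambda\to\infty$ for each $k$. Let $1/h_k$ be the least $\lambda$ with $D(P_k,\lambda)\le\frac1{2N}$. Then $h_k\to0$. Since the jumps tend to zero, $D(P_k,1/h_k)\to\frac1{2N}$, contrary to (c). The partial sums of any rearranged and grouped orthonormal eigenfunction expansion are invariant projections of finite rank, so the last assertion of (a) follows.
\end{proof}

\section{An application}

H\"ormander's condition requires a multiplier to vary slowly on the logarithmic scale. When $N=1$, Theorem \ref{loc} gives a converse in the mean, which compares the values of the multiplier at individual eigenvalues.

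\begin{thm}\label{slow}
Let $M$ be as in Theorem \ref{main}, with $N=1$. Suppose that $m(A)$ is bounded on $L^p(M)$ for some $p\in(1,\infty)$, $p\neq2$. If $\iota:\mathbb N\to\mathbb N$ is injective and $\lambda_{\iota(j)}/\lambda_j\to1$, then
$$
\lim_{J\to\infty}\frac1J\sum_{j\le J}\big|m(\lambda_{\iota(j)})-m(\lambda_j)\big|^2=0 .
$$
\end{thm}

\begin{proof}
By conjugation and duality we may assume that $m$ is real and $p<2$. Let $J_k\to\infty$, put $h_k=1/\lambda_{J_k}$, and let $0<\ve<1/2$. Apply Theorem \ref{loc} with $T_k=m(A)$ and with $\beta=1$ on $[\ve,2]$. Along a subsequence, \eqref{planch} and \eqref{trace} give, for all $g\in C_0^\infty(0,\infty)$,
$$
\limsup_k\,h^n\sum_j\big|m(\lambda_j)\beta(h\lambda_j)-g(h\lambda_j)\big|^2\le\frac{|M|}{(2\pi)^n}\int_{\R^n}\big|\sigma(|\xi|)-g(|\xi|)\big|^2d\xi .
$$
Choose $g$ so that the right side is less than $\ve$. If $2\ve\le h\lambda_j\le1$ and $k$ is large, then $\beta(h\lambda_j)=\beta(h\lambda_{\iota(j)})=1$, and $g(h\lambda_{\iota(j)})-g(h\lambda_j)$ tends to zero uniformly in $j$. Since $\iota$ is injective and $J_k$ is comparable to $h^{-n}$, these indices contribute $O(\ve)$ to the average. The indices with $h\lambda_j<2\ve$ contribute $O(\ve^n)$, because $m$ is bounded on the spectrum. As $(J_k)$ and $\ve$ were arbitrary, the proof is complete.
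\end{proof}

This conclusion fails on the torus $\R^n/2\pi\mathbb Z^n$. There the multiplier $m(\lambda)=e^{i\pi\lambda^2}$ acts as translation by $(\pi,\dots,\pi)$, so it is an isometry of every $L^p$. Yet it changes sign whenever a frequency is moved by a coordinate unit vector.

\end{document}
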